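\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\T}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title{Regularity of Monge's Optimal Transport\\ and of its Entropic Selection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove full interior regularity for Monge's problem with the Euclidean cost in two cases. The first is that of log-concave marginals with disjoint compact supports, in any dimension. The second is that of H\"older densities whose supports are separated by a hyperplane, in dimensions two and three. In both cases the Kantorovich potential is $C^{2,\alpha}$ throughout the region where mass moves, with no exceptional rays. The transport density, the ray-monotone optimal map and the plan selected by entropic regularization are therefore H\"older continuous across rays. For continuous densities or strictly convex supports, the transport density is continuous in the whole space. The proof rests on a rigidity theorem for a nonlocal equation of Monge--Amp\`ere type that expresses the balance of mass on a ray. We also show that in dimension three, unlike in the plane, continuity of the densities is not enough.
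\end{abstract}

\section{Introduction}

Monge's problem asks how to move one probability measure onto another so that the mean distance travelled is least. Solutions were constructed by Evans and Gangbo \cite{EG}, Caffarelli, Feldman and McCann \cite{CFM}, Trudinger and Wang \cite{TW} and Ambrosio \cite{Amb}. These constructions share one picture: mass moves along non-crossing segments, the transport rays, and the problem splits into one-dimensional problems. The same splitting underlies the localization method of convex and Riemannian geometry \cite{KLS,Kla}.

Each ray carries many optimal couplings, and entropic regularization selects one of them. Aryan and Ghosal \cite{AG} described the selected plan by an entropy minimization on each ray. Nutz and Zhong \cite{NZ} proved convergence to such a plan by a variational method. These descriptions leave open how the one-dimensional problem changes from a ray to its neighbours. One needs to know this in order to localize on a given ray by passing to the limit along nearby rays, as in \cite{AG}.

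The conditional measures on a ray contain a Jacobian made of second derivatives of the Kantorovich potential, and a priori these are only bounded and measurable. Continuous dependence on the ray is thus a question of $C^2$ regularity. The continuity of the optimal map and of the transport density depends on the same question. In the plane, Fragal\`a, Gelli and Pratelli \cite{FGP} proved these continuity properties for disjoint convex supports. This paper treats higher dimensions.

Let $\mu=p\,dx$ and $\nu=q\,dy$ be probability measures on $\R^d$ with compact supports $\X$ and $\Y$. We consider
\begin{equation}\label{eq:MK}
\min_{\pi\in\Gamma(\mu,\nu)}\int|x-y|\,d\pi(x,y),
\end{equation}
where $\Gamma(\mu,\nu)$ is the set of couplings. Fix a Kantorovich potential $u$: a $1$-Lipschitz function such that $u(y)-u(x)=|x-y|$ on the support of every optimal plan. A \emph{transport segment} is a segment $[x,y]$ with $x\in\X$, $y\in\Y$ and $u(y)-u(x)=|x-y|$. A \emph{transport ray} is a maximal transport segment. The region where mass moves is
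\[
\T:=\bigcup\big\{\,]x,y[\ :\ [x,y]\text{ is a transport segment},\ p(x)>0,\ q(y)>0\big\}.
\]
Three objects are attached to \eqref{eq:MK}.
\begin{itemize}
\item The \emph{transport density} is $\sigma:=\int\mathcal H^1|_{[x,y]}\,d\pi(x,y)$, for any optimal $\pi$.
\item The \emph{ray-monotone map} $T$ is the optimal map that is nondecreasing on each ray.
\item The \emph{entropic plan} $\pi^0$ is the optimal plan whose restriction to almost every ray $\mathcal R$ minimizes
\begin{equation}\label{eq:rayEOT}
\mathsf H\big(\pi\,\big|\,|x-y|^{\frac{d-1}2}\mu_{\mathcal R}\otimes\nu_{\mathcal R}\big),\qquad \pi\in\Gamma(\mu_{\mathcal R},\nu_{\mathcal R}).
\end{equation}
Here $\mathsf H$ is relative entropy and $\mu_{\mathcal R},\nu_{\mathcal R}$ are the conditional measures on $\mathcal R$.
\end{itemize}
For Lipschitz densities with separated supports, $\pi^0$ is the limit as $\eps\to0$ of the minimizers of $\int|x-y|\,d\pi+\eps\mathsf H(\pi|\mu\otimes\nu)$ \cite{NZ}. We write $\pi^0_x$ for the conditional law of $y$ given $x$.

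We work under one of the following assumptions.
\begin{itemize}
\item[(A)] The dimension $d\ge2$ is arbitrary, $\X\cap\Y=\emptyset$, and $p,q$ are log-concave. We set them to zero on the boundaries of their supports, and $\alpha\in(0,1)$ is arbitrary.
\item[(B)] We have $d\in\{2,3\}$, and a hyperplane strictly separates $\X$ from $\Y$. Each of $p,q$ is the product of a function in $C^{0,\alpha}(\R^d)$, $0<\alpha<1$, with the indicator of a bounded open convex set.
\end{itemize}
Assumption (A) covers uniform measures on two disjoint convex bodies. Assumption (B) covers all compactly supported H\"older densities with separated supports, convex or not.

\begin{theorem}\label{thm:main}
Assume \textup{(A)} or \textup{(B)}.
\begin{enumerate}
\item[(a)] The set $\T$ is open, $\mu(\T)=\nu(\T)=1$, and $u\in C^{2,\alpha}_{\rm loc}(\T)$. The measure $\sigma$ has a density that is positive and locally $C^{0,\alpha}$ in $\T$, and zero outside $\T$.
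\item[(b)] Suppose also that every line meets the discontinuity sets of $p$ and $q$ in a set of length zero. Then this density is continuous on $\R^d$. Moreover, every point of $\{p>0\}\cup\{q>0\}$ outside $\T$ is an endpoint of a transport ray.
\item[(c)] The map $x\mapsto\pi^0_x$ has a version that is locally $C^{0,\alpha}$ on $\T\cap\{p>0\}$ for the $1$-Wasserstein distance.
\item[(d)] If $\{p>0\}$ and $\{q>0\}$ are convex, as they are under \textup{(A)}, then $T$ is a homeomorphism from $\T\cap\{p>0\}$ onto $\T\cap\{q>0\}$. Both $T$ and $T^{-1}$ are locally $C^{0,\alpha}$.
\end{enumerate}
\end{theorem}

\begin{remark}
The extra hypothesis in (b) holds when the densities are continuous on $\R^d$, and when the convex sets in (A) or (B) are strictly convex. Endpoints have to be left out of (c) and (d), because several rays may start from one point. Example~\ref{ex:cont} shows that the H\"older condition in (B) cannot be replaced by continuity when $d=3$. We do not know whether the theorem holds for $d\ge4$ with H\"older densities that are not log-concave.
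\end{remark}

\subsection{Proof Sketch}
Let $w$ be the trace of $u$ on a separating hyperplane, and put $n=d-1$. Rescale $w$ quadratically around the point where a given ray crosses the hyperplane. Every limit $W$ is a $C^{1,1}$ function on $\R^n$ that satisfies
\begin{equation}\label{eq:sketch}
\int_{J(\xi)}\big(q_*(t)-p_*(t)\big)\det\big(I+tD^2W(\xi)\big)\,dt=0 .
\end{equation}
Here $p_*,q_*$ are the densities along the given ray, and $J(\xi)$ is the time interval during which the ray through $\xi$ has not met another ray. The interval depends on all of $W$, so the equation is nonlocal. It has no evident concavity, and it degenerates on rays that carry little mass.

We first show, by improvement of flatness, that $w$ is $C^{2,\alpha}$ near the ray as soon as one limit $W$ is a quadratic polynomial. The main task is to find such a limit on \emph{every} ray that carries mass.

Write \eqref{eq:sketch} as $G[W]=F[W]$, where $G$ is the mass that the ray delivers and $F$ is the mass that it collects. For log-concave densities, a projective change of the variable $t$ and the Borell--Brascamp--Lieb inequality show that $1/G$ and $1/F$ are convex functionals of $W$. Hence the constraint $G\ge\delta$ is preserved by linear diffusions. It follows that the largest function below $W$ with $G\ge\delta$ also satisfies $F\ge\delta$. Sliding this envelope against the corresponding upper envelope gives a uniform lower bound on the mass of the rays. A parabolic version of the argument shows that the mass is constant after a blow-down, and a second blow-down is quadratic.

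For $n=2$ we do not need log-concavity. The same sliding argument applies to ordinary convex envelopes, and the remaining case is settled by the discreteness of planar quasiregular maps.

\subsection{Background}
For the quadratic cost, regularity on convex domains is due to Caffarelli \cite{Caf}. Ma, Trudinger and Wang \cite{MTW} extended the theory to a class of costs with invertible mixed Hessian, and De Philippis and Figalli \cite{DPF} proved partial regularity for general twisted costs with invertible mixed Hessian. The mixed Hessian of $|x-y|$ is singular everywhere, so these results do not apply to it.

To our knowledge, the published continuity theorems for Monge's cost are planar. The theorem of \cite{FGP} concerns positive continuous densities on disjoint convex sets. It gives continuity of $\sigma$, and of an optimal map away from the ends of rays. Li, Santambrogio and Wang \cite{LSW2} treated certain overlapping supports in the plane. Counterexamples to stronger global estimates appear in \cite{LSW1,CI,Dwe}. In higher dimensions $\sigma$ is known to be unique and absolutely continuous \cite{FM,Amb}, and, under additional assumptions, locally Lipschitz along each ray \cite{EG}.

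On the line, the entropic selection problem was solved by Di Marino and Louet \cite{DML} and, for arbitrary marginals, by Ley \cite{Ley}. The weight $|x-y|^{(d-1)/2}$ in \eqref{eq:rayEOT} is from \cite{AG,NZ}. We use conditional measures, as \cite{NZ} does. Our proofs do not use the results of these four papers.

Several of our tools have known antecedents. The flatness lemma follows the strategy of Savin's small perturbation theorem \cite{Sav}. Streets and Warren \cite{SW} and Collins \cite{Col} proved Evans--Krylov estimates for local equations that are the sum of a convex and a concave operator. The idea that one summand is a subsolution of the linearized equation comes from their work; here the equation is nonlocal and degenerate, and the solution is only $C^{1,1}$. Our lower bound on the mass plays the role of Pogorelov's estimate \cite{Pog}. The envelopes are related to those of Alvarez, Lasry and Lions \cite{ALL} and to Nisio's semigroup \cite{Nis}. The use of quasiregular gradients in two variables is classical \cite{Nir}.

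\subsection{Structure of the Paper}
Section~\ref{sec:prelim} derives the equation on rays. Section~\ref{sec:proof} proves the flatness lemma and deduces Theorem~\ref{thm:main} from the existence of a quadratic limit. Section~\ref{sec:limit} proves that such a limit exists. Section~\ref{sec:aux} contains three elementary lemmas and the example.

\section{Preliminaries}\label{sec:prelim}
Throughout, $n=d-1$, and the positive constants $c,C$ may change from line to line. For a symmetric matrix, $M\ge\ell$ means $M\ge\ell I$, and $|M|$ is the operator norm. A function is $C^{1,1}$ if its Hessian is bounded. After a rigid motion,
\[
\X\subset\{x_d\le-c_0\},\qquad \Y\subset\{x_d\ge c_0\},\qquad c_0>0.
\]
We identify $\{x_d=0\}$ with $\R^n$ and fix $L>\operatorname{diam}(\X\cup\Y)$. The densities are bounded, and they are continuous on the open sets $\{p>0\}$ and $\{q>0\}$.

\subsection{Dual Formulation}
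Every point of $\X\cup\Y$ is an end of a transport segment. Replacing $u$ by $\min_{x\in\X}(u(x)+|\cdot-x|)$ does not change it on any transport segment, and we make this replacement. Let $Z\subset\R^n$ be the compact set of points where transport segments cross the hyperplane. Let $D\subset\R^n$ be a closed ball containing $Z$ in its interior, and put $w=u|_D$. Then $w$ is semiconcave, its Lipschitz constant is less than $1$, and
\begin{equation}\label{eq:HL}
u(y)=\min_{\zeta\in D}\big(w(\zeta)+|y-\zeta|\big)\ \ (y\in\Y),\qquad
u(x)=\max_{\zeta\in D}\big(w(\zeta)-|x-\zeta|\big)\ \ (x\in\X).
\end{equation}
The extremum is attained at the crossing point of any transport segment with that end.

\subsection{Transport Rays}
For distinct $z,\zeta\in D$ and a unit vector $e$ with $e_d>0$, set
\[
\kappa(z,e;\zeta)=\frac{2\big(w(\zeta)-w(z)-e\cdot(\zeta-z)\big)}{|\zeta-z|^2-(w(\zeta)-w(z))^2}.
\]
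The denominator is comparable to $|\zeta-z|^2$. Expanding the squares gives
\begin{equation}\label{eq:id}
|z+te-\zeta|^2-\big(w(z)+t-w(\zeta)\big)^2=\Big(|\zeta-z|^2-(w(\zeta)-w(z))^2\Big)\big(1+t\kappa(z,e;\zeta)\big).
\end{equation}
Together with \eqref{eq:HL} and the Lipschitz bound on $u$, this proves the following.

\begin{lemma}\label{lem:ray}
Suppose $z+te\in\X\cup\Y$. Then $u(z+te)=w(z)+t$ if and only if $1+t\kappa(z,e;\zeta)\ge0$ for all $\zeta\ne z$. If all these inequalities are strict, every transport segment with end $z+te$ passes through $z$.
\end{lemma}

At $z\in Z$ the function $w$ is touched from above and from below by smooth functions. So it is differentiable there, and the segments through $z$ have direction $e(z)=(\nabla w(z),\sqrt{1-|\nabla w(z)|^2})$. Define
\[
X(z,t)=z+te(z),\qquad I(z)=[a(z),b(z)]=\{t\in[-L,L]:1+t\kappa(z,e(z);\zeta)\ge0\ \ \forall\zeta\ne z\}.
\]
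We call $X(z,I(z))$ the \emph{needle} through $z$. It contains the transport ray through $z$, and the two have the same intersection with $\X\cup\Y$. The function $a$ is lower semicontinuous, and $b$ is upper semicontinuous.

Since $I(z)\supset[-c_0,c_0]$, we have $|\kappa(z,e(z);\cdot)|\le1/c_0$. With semiconcavity this gives, for $z\in Z$ and $\zeta\in D$,
\begin{equation}\label{eq:C11}
|w(\zeta)-w(z)-\nabla w(z)\cdot(\zeta-z)|\le C|\zeta-z|^2,\qquad|\nabla w(\zeta)-\nabla w(z)|\le C|\zeta-z|,
\end{equation}
the second wherever $\nabla w(\zeta)$ exists. In particular $e$ is Lipschitz on $Z$.

The map $X$ is injective on $\{(z,t):a(z)<t<b(z)\}$. Indeed, if $X(z,t)=X(z',t')$ with $z\neq z'$ and $t,t'>0$, then \eqref{eq:id} gives both $w(z')+t'>w(z)+t$ and the reverse inequality. Negative times are treated alike.

\subsection{Restriction of Measures to Transport Rays}
Let $p_z(t)=p(X(z,t))$, $q_z(t)=q(X(z,t))$ and $f_z=q_z-p_z$. Note that $tf_z(t)\ge0$. By Alexandrov's theorem we may define, for almost every $z\in Z$,
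\[
g(z)=I-\nabla w\otimes\nabla w,\qquad S(z)=g^{-1/2}D^2w\,g^{-1/2},\qquad Q_z(t)=\det(I+tS(z)).
\]
Letting $\zeta\to z$ in the definition of $I(z)$ shows that $I+tS(z)\ge0$ for $t\in I(z)$.

At height $x_d$, the needle through $z$ has horizontal position $z+x_d\nabla w/\sqrt{1-|\nabla w|^2}$. The derivative of this expression in $z$ is $I+tg^{-1}D^2w$. Hence the Jacobian of $X$ is $e_d(z)Q_z(t)$. The ends of the needles form a null set, being the Lipschitz image of two graphs. By the area formula, $\mu$ and $\nu$ become $p_zQ_ze_d\,dt\,dz$ and $q_zQ_ze_d\,dt\,dz$ in the coordinates $(z,t)$, $t\in I(z)$. An optimal plan preserves $z$. Therefore
\begin{equation}\label{eq:E}
\int_{a(z)}^{b(z)}f_z(t)Q_z(t)\,dt=0\qquad\text{for a.e. }z\in Z.
\end{equation}
Counting the mass that passes a given point of the needle gives, almost everywhere,
\begin{equation}\label{eq:sigma}
\sigma(X(z,t))=\frac1{Q_z(t)}\int_t^{b(z)}f_zQ_z=-\frac1{Q_z(t)}\int_{a(z)}^tf_zQ_z .
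\end{equation}
The conditional measures $\mu_z$ and $\nu_z$ are the normalizations of $p_zQ_z\,dt$ and $q_zQ_z\,dt$ on $I(z)$.

We call $z\in Z$ \emph{active} if $\int_{I(z)}p_z>0$ and $\int_{I(z)}q_z>0$. By \eqref{eq:E}, the needles of inactive points are negligible for $\mu$, $\nu$ and $\sigma$.

\subsection{Rescaling}
Fix $z_0\in Z$ and $r>0$. Put $z(\xi)=z_0+r\,g(z_0)^{-1/2}\xi$ and
\[
w_r(\xi)=r^{-2}\big(w(z(\xi))-w(z_0)-\nabla w(z_0)\cdot(z(\xi)-z_0)\big),\qquad z(\xi)\in D.
\]
By \eqref{eq:C11}, $|w_r|\le C|\xi|^2$ and $|\nabla w_r|\le C|\xi|$. We say that $e$ has \emph{slope} $m$ if its horizontal part is $\nabla w(z_0)+r\,g(z_0)^{1/2}m$. For such $e$, \eqref{eq:C11} gives
\begin{equation}\label{eq:kappa}
\kappa(z(\xi),e;z(\xi'))=\big(1+O(r|\xi|+r|\xi'|)\big)\,\frac{2\big(w_r(\xi')-w_r(\xi)-m\cdot(\xi'-\xi)\big)}{|\xi'-\xi|^2}.
\end{equation}
The first factor always lies between two positive constants. Also $S(z(\xi))=D^2w_r(\xi)+O(r|\xi|)$ when $z(\xi)\in Z$.

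A \emph{tangent function} at $z_0$ is a locally uniform limit of $w_r$ along a sequence $r\to0$. Tangent functions exist. They form a set that is closed under locally uniform limits and under the dilations $W\mapsto R^{-2}W(R\,\cdot)$.

For an active point $z_*$ write $I(z_*)=[a_*,b_*]$. Let $p_*,q_*$ be the restrictions of $p_{z_*},q_{z_*}$ to $(a_*,b_*)$, extended by zero. Put $s_0=\sup\{p_*>0\}$ and $t_0=\inf\{q_*>0\}$, so that $a_*<s_0<0<t_0<b_*$. Finally, let
\[
\Delta_hv(\xi)=2|h|^{-2}\big(v(\xi+h)-v(\xi)-\nabla v(\xi)\cdot h\big),\qquad h\ne0.
\]

\begin{definition}\label{def:entire}
An \emph{entire solution} is a function $W\in C^{1,1}(\R^n)$ with
\[
-\frac1{t_0}\le D^2W\le-\frac1{s_0},\qquad-\frac{|\xi|^2}{2b_*}\le W\le-\frac{|\xi|^2}{2a_*},
\]
that satisfies \eqref{eq:sketch} almost everywhere, where $J(\xi)=\{t\in[a_*,b_*]:1+t\Delta_hW(\xi)\ge0\ \forall h\}$.
\end{definition}

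\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
We use the following regularity criterion. Part (b) is needed only in Section~\ref{sec:limit}.

\begin{lemma}\label{lem:crit}
Let $z_*$ be active.
\begin{enumerate}
\item[(a)] If some tangent function at $z_*$ is a quadratic polynomial, then $Z$ contains a neighbourhood of $z_*$ on which $w$ is $C^{2,\alpha}$.
\item[(b)] Let entire solutions $W_j$ converge locally uniformly to $W$. Suppose that all their intervals $J(\xi)$ contain a fixed neighbourhood of $[s_0,t_0]$. Then almost every point has a neighbourhood on which $W_j\to W$ in $C^2$.
\end{enumerate}
\end{lemma}

We prove the lemma in Section~\ref{sec:flat}. By Theorem~\ref{thm:tangent} below, the hypothesis of (a) holds at every active point. We now deduce Theorem~\ref{thm:main}.

\medskip\noindent\textbf{Proof of (a).}
Let $z$ vary near an active point. Taylor's formula shows that $\kappa(z,e(z);z+h)$ is $C^{0,\alpha}$ in $z$, uniformly for small $h\neq0$. For $\zeta$ at a fixed distance, $\kappa(z,e(z);\zeta)$ is uniformly Lipschitz in $z$. So the infimum and supremum of $\kappa$ over $\zeta$ are $C^{0,\alpha}$ in $z$, and hence so are $a$ and $b$. By Lemma~\ref{lem:lines}, the maps $z\mapsto p_z,q_z\in L^1(-L,L)$ are $C^{0,\alpha}$ too.

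Thus the set $Z_0$ of active points is open, and \eqref{eq:E} holds at all its points. On $\{z\in Z_0,\ a(z)<t<b(z)\}$ the map $X$ is injective and $C^{1,\alpha}$, with positive Jacobian. It is therefore a diffeomorphism onto an open set. By Lemma~\ref{lem:ray}, $\T$ is the image of the open subset where
\begin{equation}\label{eq:T}
\int_{a(z)}^tp_z>0\qquad\text{and}\qquad\int_t^{b(z)}q_z>0 .
\end{equation}
This subset has full measure for $\mu$ and $\nu$. On it, $u(X(z,t))=w(z)+t$ and $\nabla u(X(z,t))=e(z)$, so $u\in C^{2,\alpha}_{\rm loc}(\T)$. The statements about $\sigma$ follow from \eqref{eq:sigma}.

\medskip\noindent\textbf{Proof of (b).}
By dominated convergence, $z\mapsto p_z,q_z$ are now continuous from all of $Z$ to $L^1$. The polynomial $Q_z$ is a product of factors $1+t\lambda$ that are nonnegative on $I(z)\supset[-c_0,c_0]$. Hence $Q_z(s)\le CQ_z(t)$ when $s\in I(z)$ and $t$ lies between $0$ and $s$. So \eqref{eq:sigma} gives $\sigma\le C\int_a^tp_z$ for $t\le0$, and $\sigma\le C\int_t^bq_z$ for $t\ge0$.

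We also have $(\operatorname{dist}(t,\partial I(z))/L)^n\le Q_z(t)\le C$. By \eqref{eq:E}, a positive lower bound on one of $\int_{I(z)}p_z$ and $\int_{I(z)}q_z$ therefore gives one on the other. It follows that, for $\delta>0$, the set $\{\sigma\ge\delta\}$ is contained in the image of the set of $(z,t)$, $t\in I(z)$, where both integrals in \eqref{eq:T} are at least some $\delta'>0$. By the semicontinuity of $a$ and $b$, this image is a compact subset of $\T$. Thus $\sigma$ tends to zero at $\partial\T$, and it is continuous on $\R^d$.

By Remark~\ref{rem:active}, a needle that meets $\{p>0\}\cup\{q>0\}$ is active. Its interior points in this set satisfy \eqref{eq:T}. This proves the last assertion.

\medskip\noindent\textbf{Proof of (c).}
The measures $\mu_z,\nu_z$ are locally $C^{0,\alpha}$ on $Z_0$ in total variation. The minimizer of \eqref{eq:rayEOT} is $(t-s)^{n/2}e^{\mathfrak f_z(s)+\mathfrak g_z(t)}\mu_z(ds)\nu_z(dt)$, where
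\begin{equation}\label{eq:schr}
e^{-\mathfrak f_z(s)}=\int(t-s)^{n/2}e^{\mathfrak g_z(t)}\nu_z(dt),\qquad e^{-\mathfrak g_z(t)}=\int(t-s)^{n/2}e^{\mathfrak f_z(s)}\mu_z(ds).
\end{equation}
On $[-L,-c_0]\times[c_0,L]$ the kernel lies between two positive constants. By Birkhoff's theorem \cite{Bir}, the maps $\mathfrak g\mapsto\mathfrak f$ and $\mathfrak f\mapsto\mathfrak g$ in \eqref{eq:schr} contract the oscillation seminorm by a factor independent of the marginals. Their values have uniformly bounded oscillation. On such functions they are Lipschitz in the marginals for total variation. So the fixed point is locally $C^{0,\alpha}$ in $z$, up to an additive constant, and (c) follows.

\medskip\noindent\textbf{Proof of (d).}
The map $T$ sends $X(z,s)$ to $X(z,t)$, where $\int_{a(z)}^sp_zQ_z=\int_0^tq_zQ_z$. Both sides are locally $C^{0,\alpha}$. On the intervals where $p_z>0$ and $q_z>0$ inside $(a(z),b(z))$, their derivatives in $s$ and $t$ are locally bounded below. By \eqref{eq:E} they have the same range. This proves (d).\qed

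\subsection{Proof of Lemma~\ref{lem:crit}}\label{sec:flat}
For $z_0\in Z$ and $0<r\le\rho_0$, with $\rho_0$ small and fixed, let
\[
E(r)=\min_P\sup_{B_1}|w_r-P|,
\]
where $P$ ranges over polynomials of degree at most two. Then $E\le C$. Let $I_r$ be the union of the intervals $I(z(\xi))$ over $|\xi|\le1$ with $z(\xi)\in Z$. It is a closed interval, by semicontinuity.

\begin{lemma}\label{lem:flat}
Let $m_0>0$. For every small $\theta>0$ there is $\eta_0>0$ with the following property. Let $z_0\in Z$ lie in a small fixed neighbourhood of $z_*$. Suppose that $\eta\le\eta_0$, that $r^\alpha\le\eta_0\eta$, that $\int_{I_r}p_{z_0}\ge m_0$ and $\int_{I_r}q_{z_0}\ge m_0$, and that
\begin{equation}\label{eq:decay}
E(\rho)\le\eta(\rho/r)^\alpha
\end{equation}
for $r\le\rho\le\rho_0$. Then:
\begin{enumerate}
\item[(i)] \eqref{eq:decay} holds for $\theta^2r\le\rho\le\theta r$;
\item[(ii)] the endpoints of $I_{\theta r}$ are within $\sqrt\eta$ of those of $I_r$;
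\item[(iii)] every point of $B_{1/2}$ is within $\theta$ of some $\xi$ with $z(\xi)\in Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a sequence of such data with $\eta\to0$ and $r^\alpha=o(\eta)$. It suffices to prove (i)--(iii) along a subsequence, for all $\theta$ below a threshold that does not depend on the sequence.

Write $I_r=[A,B]$. Let $P$ be optimal at scale $r$, and put $M=D^2P$ and $\omega=(w_r-P)/\eta$. The coefficients of $P$ are bounded, and $|\omega|\le1$ on $B_1$. Comparing the optimal polynomials at consecutive dyadic scales gives
\begin{equation}\label{eq:tail}
|\omega(\xi)|\le C(1+|\xi|)^{2+\alpha}
\end{equation}
for $|\xi|\le\rho_0/r$. For larger $\xi$ the same bound follows from $|w_r-P|\le C|\xi|^2$ and $r^\alpha\le\eta$.

Choose $|\xi_1|\le1$ with $b(z(\xi_1))=B$. Apply \eqref{eq:kappa} at $\xi_1$ with $\xi'=\xi_1\pm v$, $|v|=1$, and add. This gives $M\ge-1/B-C\eta$. In the same way $M\le-1/A+C\eta$. Set
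\[
\Psi(S)=\int_A^Bf_{z_0}(t)\det(I+tS)\,dt,\qquad D\Psi(M)=\int_A^Btf_{z_0}(t)\operatorname{cof}(I+tM)\,dt .
\]
Along a subsequence, $D\Psi(M)\to\mathbb A$. We have $tf_{z_0}\ge0$, and at least $m_0/2$ of the mass of $q_{z_0}$ on $[0,B]$ lies at a fixed distance from $0$ and $B$. So $c\le\mathbb A\le C$, with constants independent of the sequence.

Put $|\xi|_*^2=\xi\cdot\mathbb A^{-1}\xi$. For large fixed $K$ and $y\in B_{3/4}$ define
\[
\omega_K(y)=\min_{|\xi|\le1}\big(\omega(\xi)+\tfrac K2|\xi-y|_*^2\big),\qquad\omega^K(y)=\max_{|\xi|\le1}\big(\omega(\xi)-\tfrac K2|\xi-y|_*^2\big).
\]
We call the minimizers \emph{contact points}. Each lies within $C/\sqrt K$ of its $y$. The estimates below are uniform over contact points, and each has a symmetric version for the maximizers.

\emph{Step 1: contact points have long needles.} Let $\bar\lambda=\max\{\lambda_{\min}(M)+1/B,\sqrt\eta\}$. We claim that every contact point $\xi_0$ satisfies
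\begin{equation}\label{eq:long}
z(\xi_0)\in Z,\qquad b(z(\xi_0))\ge B-\delta,\qquad\delta=o(\eta/\bar\lambda).
\end{equation}
At $\xi_0$, a quadratic polynomial with Hessian $M-\eta K\mathbb A^{-1}$ touches $w_r$ from below on $B_1$. Let $e$ be the direction whose slope is the gradient of this polynomial at $\xi_0$. Fix $1<\beta<1/\alpha$ and put $R=(\bar\lambda/\eta)^\beta$. Then $\eta R^\alpha=o(\bar\lambda)$ and $1/R=o(\eta/\bar\lambda)$.

For $|\xi'|\le R$, use \eqref{eq:kappa}, \eqref{eq:tail} and $\min(1,rR)\le\eta R^\alpha$ to get
\[
\kappa(z(\xi_0),e;z(\xi'))\ge\lambda_{\min}(M)-C_K\eta R^\alpha\ge-1/B-o(\eta/\bar\lambda).
\]
The last step is checked separately for $\bar\lambda>\sqrt\eta$ and for $\bar\lambda=\sqrt\eta$.

For $|\xi'|\ge R$, compare with the needle at $\xi_1$. After division by $r^2$, the numerators of the two quotients $\kappa$ differ by $O(|\xi'|)$, and so do their denominators. The denominators have order $|\xi'|^2$. Hence $\kappa(z(\xi_0),e;z(\xi'))\ge-1/B-C/R$.

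Thus $1+t\kappa>0$ for $0\le t\le B-\delta$, with $\delta=o(\eta/\bar\lambda)$. By Lemma~\ref{lem:lines}, the segment $z(\xi_0)+[0,B-\delta]e$ meets $\{q>0\}$. Lemma~\ref{lem:ray} now gives $z(\xi_0)\in Z$ and $e=e(z(\xi_0))$, which proves \eqref{eq:long}. Taking $C/\sqrt K<\theta$ proves (ii) and (iii).

\emph{Step 2: a linear inequality.} Consider a contact point at which $w$ is twice differentiable and \eqref{eq:E} holds. The point $y=\xi_0+K^{-1}\mathbb A\nabla\omega(\xi_0)$ is a Lipschitz function of $\xi_0$, by \eqref{eq:C11} and Step 1. So for almost every $y$ all contact points are of this kind.

Let $S'\le S(z(\xi_0))$ with $S'=M+O(\eta)$, and let $Q'(t)=\prod_i(1+t\lambda_i(S'))_+$. Write $z=z(\xi_0)$. On $I(z)$ we have $Q'\le Q_z$ for $t\ge0$ and $Q'\ge Q_z$ for $t\le0$. Since $a(z)\ge A$, equation \eqref{eq:E} yields
\[
\int_A^{B-\delta}f_zQ'\le0 .
\]
We make three changes in this integral, each at cost $o(\eta)$.
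\begin{itemize}
\item We extend it to $B$. The cost is $O(\bar\lambda\delta)$, since $Q'\le C\bar\lambda$ on $[B-\delta,B]$.
\item We replace $f_z$ by $f_{z_0}$. The cost is $O(r^\alpha)$, by Lemma~\ref{lem:lines}.
\item We replace $Q'$ by $\det(I+tS')$. The two differ by $O(\eta)$ on a set of length $O(\eta)$.
\end{itemize}
Therefore $\Psi(S')\le o(\eta)$.

Write $S(z)=M+\eta N$, so that $N=D^2\omega(\xi_0)+o(1)\ge-C_K$. Let $N_J$ be obtained by truncating the eigenvalues of $N$ from above at $J$. Put $c_\eta=\Psi(M)/\eta$. Taking $S'=M+\eta N_J$ gives $c_\eta+\tr(\mathbb AN_J)\le o(1)$ for each fixed $J$. In particular $c_\eta$ is bounded above, and by symmetry it is bounded below. We may assume $c_\eta\to c_\infty$; this number does not depend on $K$. For large $J$ the inequality forces $N_J=N$. Hence
\begin{equation}\label{eq:lin}
\tr(\mathbb AD^2\omega(\xi_0))\le-c_\infty+o(1).
\end{equation}

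\emph{Step 3: compactness.} The function $\omega_K$ is semiconcave, and $D^2\omega_K(y)\le D^2\omega(\xi_0)$ for almost every $y$. So, in distributions on $B_{3/4}$,
\begin{equation}\label{eq:supsub}
\tr(\mathbb AD^2\omega_K)\le-c_\infty+o(1),\qquad\tr(\mathbb AD^2\omega^K)\ge-c_\infty-o(1).
\end{equation}
The matrix $I+K^{-1}\mathbb AD^2\omega(\xi_0)$ has nonnegative eigenvalues. By \eqref{eq:lin} and the arithmetic--geometric mean inequality, the Jacobian of $\xi_0\mapsto y$ is eventually at most $1+C/K$. The area formula gives
\[
\int_{B_{3/4}}(1-\omega_K)\le\int_{B_{3/4}}\big(1-\omega(\xi_0(y))\big)\,dy\le\Big(1+\frac CK\Big)\int_{B_{3/4+C/\sqrt K}}(1-\omega).
\]
With the symmetric bound, $\int_{B_{3/4}}(\omega^K-\omega_K)\le C/\sqrt K$. By \eqref{eq:supsub} and the mean value inequality, $\omega^K-\omega_K\le C/\sqrt K+o(1)$ on $B_{1/2}$.

Now $\omega_K\le\omega\le\omega^K$, and for fixed $K$ the functions $\omega_K$ are equi-Lipschitz. So a subsequence of $\omega$ converges uniformly on $B_{1/2}$. By \eqref{eq:supsub}, its limit solves $\tr(\mathbb AD^2\omega_\infty)=-c_\infty$, and $|\omega_\infty|\le1$. On $B_{1/4}$, the function $\omega_\infty$ differs from its second-order Taylor polynomial at $0$ by at most $C_1|\xi|^3$. Here $C_1$ depends only on $n$ and the bounds for $\mathbb A$. Thus $E(sr)\le\eta(C_1s+o(1))$ for $\theta^2\le s\le\theta$. This proves (i) whenever $\theta\le1/4$ and $C_1\theta^{1-\alpha}\le1/2$.
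\end{proof}

To prove Lemma~\ref{lem:crit}(a), let $3m_0=\min(\int p_*,\int q_*)$. Fix a small $\theta$, and fix $\eta\le\eta_0$ with $\|p+q\|_\infty\sum_{j\ge0}(\eta\theta^{j\alpha})^{1/2}\le m_0$. Since $E\le C$, the bound \eqref{eq:decay} is automatic for $\rho\ge Rr$, where $R$ depends only on $\eta$. Because $z_*$ has a quadratic tangent function, there are arbitrarily small $r$ for which \eqref{eq:decay} holds strictly at $z_*$ on $[\theta r,Rr]$. Fix such an $r$ with $r^\alpha\le\eta_0\eta$.

For all $z_0\in Z$ close to $z_*$, the bound \eqref{eq:decay} then holds on $[\theta r,\rho_0]$. Also $I_r\supset I(z_*)$ carries mass at least $2m_0$ for both $p_{z_0}$ and $q_{z_0}$. Apply Lemma~\ref{lem:flat} successively with $(\theta^jr,\theta^{j\alpha}\eta)$, $j\ge0$. By (ii), the masses stay above $m_0$. We obtain $E(\rho)\le C\rho^\alpha$ for all $\rho$, uniformly in $z_0$.

Suppose that points outside $Z$ come arbitrarily close to $z_*$. Take such a point, and let $z_0$ be a nearest point of $Z$. Then $z_0$ lies on the boundary of an open ball disjoint from $Z$. For small $\theta$ this contradicts (iii) at small scales. So $z_*$ is interior to $Z$, and Campanato's criterion gives $w\in C^{2,\alpha}$ near $z_*$.

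For (b), observe that Lemma~\ref{lem:flat} and its proof apply to entire solutions, with uniform constants. One takes $Z=D=\R^n$, $g=I$, $I(z)=J(z)$ and $f_z=q_*-p_*$, and defines $\kappa$ by the last quotient in \eqref{eq:kappa}. The error terms in $r$ then vanish. By assumption, the masses have a common lower bound. Let $W$ be twice differentiable at $\xi_0$, and choose $r$ as above. Then \eqref{eq:decay} holds on $[\theta r,\rho_0]$ for all $W_j$ with $j$ large and all centres near $\xi_0$. The iteration bounds $W_j$ in $C^{2,\alpha}$ near $\xi_0$.\qed

\section{Limit Theory of Rescaled Potentials}\label{sec:limit}
This section shows that the criterion of Lemma~\ref{lem:crit} is always met.

\begin{theorem}\label{thm:tangent}
Assume \textup{(A)} or \textup{(B)}. At every active point, some tangent function is a quadratic polynomial.
\end{theorem}

The theorem follows from three lemmas. A \emph{dilation limit} of $W$ is a locally uniform limit of functions $R_j^{-2}W(R_j\,\cdot)$ with $R_j>0$.

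\begin{lemma}\label{lem:entire}
Every tangent function at an active point is an entire solution.
\end{lemma}

\begin{lemma}\label{lem:lc}
If $p_*$ and $q_*$ are log-concave, every tangent function at $z_*$ has a quadratic dilation limit.
\end{lemma}

\begin{lemma}\label{lem:2d}
If $n\le2$, every entire solution has a quadratic dilation limit.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:tangent}]
Take any tangent function. It has a quadratic dilation limit, by Lemma~\ref{lem:lc} under (A), and by Lemmas~\ref{lem:entire} and~\ref{lem:2d} under (B). A dilation limit of a tangent function is a tangent function.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:entire}}
Let $w_r\to W$ at $z_*$. The growth bounds in Definition~\ref{def:entire} follow from \eqref{eq:kappa} with $\xi=0$. They show that $\Phi_t=|\xi|^2/2+tW$ grows quadratically for $t\in(a_*,b_*)$. So for almost every $y$, the function $\Phi_t(\xi)-y\cdot\xi$ has a unique minimizer $\xi_t(y)$. We claim that
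\begin{equation}\label{eq:balance}
\int(q_*-p_*)(t)\int_{\R^n}\chi(\xi_t(y))\,dy\,dt=0\qquad\text{for all }\chi\in C_c(\R^n).
\end{equation}

Put $Y_r(y,t)=z(y)+te(z_*)$. When $Y_r\in\X\cup\Y$, let $z(\xi^r)$ be the crossing point of a transport segment with end $Y_r$. It is unique almost everywhere. The two ends of a segment have the same crossing point, so
\[
\iint(q-p)(Y_r)\,\chi(\xi^r)\,dy\,dt=0.
\]
Where the integrand is nonzero, $|y|\le C$ because $e$ is Lipschitz. There also $a_*-o(1)\le t\le b_*+o(1)$, by the semicontinuity of $a$ and $b$.

Fix $y$, and fix $t$ with $q_*(t)>0$. For small $r$, the point $z(\xi^r)$ minimizes $w(\zeta)+|Y_r-\zeta|$. When $y=0$, this function exceeds its value at $z_*$ by at least $c(t)|\zeta-z_*|^2$, by \eqref{eq:id}. For general $y$ the excess changes by $O(r|\zeta-z_*|)$. So $\xi^r$ stays bounded. After subtracting a constant and dividing by $r^2$, the function converges locally uniformly to $W(\xi)+|y-\xi|^2/(2t)$. Hence $\xi^r\to\xi_t(y)$ for almost every $y$. Negative $t$ are treated alike. Finally, $p$ and $q$ are continuous at almost every point of the line of an active needle. Dominated convergence gives \eqref{eq:balance}.

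Next we prove the Hessian bounds. Let $Z_\infty$ be the closed set of points at which both $\Phi_{s_0}$ and $\Phi_{t_0}$ have a supporting affine function. The point $\xi_t(y)$ has this property for $\Phi_{t_0}$ if $t\ge t_0$, and for $\Phi_{s_0}$ if $t\le s_0$. By \eqref{eq:balance}, $\xi_t(y)\in Z_\infty$ for almost every $(y,t)$ with $q_*(t)+p_*(t)>0$. Passing to limits, for $t\in\{s_0,t_0\}$ and \emph{every} $y$, some minimizer of $\Phi_t-y\cdot\xi$ lies in $Z_\infty$.

Write $s=s_0$ and $t=t_0$, and define
\[
\varphi(x)=\frac{|x|^2}2+(t-s)\max_\xi\Big(W(\xi)+\frac{|x-\xi|^2}{2s}\Big),\quad
\psi(y)=\frac{|y|^2}2-(t-s)\min_\xi\Big(W(\xi)+\frac{|y-\xi|^2}{2t}\Big).
\]
Testing with $\xi=(tx-sy)/(t-s)$ gives $\varphi(x)+\psi(y)\ge x\cdot y$, with equality exactly when this $\xi$ is optimal in both formulas. At $\xi\in Z_\infty$ the function $W$ is differentiable, and equality holds for $x=\xi+s\nabla W(\xi)$, $y=\xi+t\nabla W(\xi)$. By the previous paragraph, every $x$ and every $y$ belongs to such a pair. Thus $\varphi$ and $\psi$ are conjugate convex functions.

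Given any $\xi$, minimize $t|x|^2/2+|s|\varphi(x)-(t-s)\xi\cdot x$. This produces $x$ and $y\in\partial\varphi(x)$ with $tx-sy=(t-s)\xi$. Equality holds for this pair, so $\xi\in Z_\infty$. Hence $\Phi_{s_0}$ and $\Phi_{t_0}$ are convex, which gives the Hessian bounds.

The Lipschitz map $\nabla\Phi_t$ sends $\{\xi:t\in J(\xi)\}$ onto $\R^n$, and its inverse is $\xi_t$ almost everywhere. The area formula turns \eqref{eq:balance} into \eqref{eq:sketch}.\qed

\begin{remark}\label{rem:active}
The proof of \eqref{eq:balance} works at any $z_*\in Z$ such that $p$ and $q$ are continuous at almost every point of the line through its needle. At such a point, $\int p_*>0$ if and only if $\int q_*>0$.
\end{remark}

\subsection{Envelopes and Sliding}
Let $W$ be an entire solution. For $v\in C^{1,1}$ put $\Lambda_-v=\inf_h\Delta_hv$ and $\Lambda_+v=\sup_h\Delta_hv$. Then $\Lambda_-v\le D^2v\le\Lambda_+v$ almost everywhere. Substitute $\tau=-1/t$, and set $\gamma(\tau)=|t|^{n+2}q_*(t)$ and $\beta(\tau)=|t|^{n+2}p_*(t)$. Define
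\[
G(M,\ell)=\int_{\tau<\min(\ell,\lambda_{\min}(M))}\det(M-\tau)\,\gamma(\tau)\,d\tau,\qquad
F(M,k)=\int_{\tau>\max(k,\lambda_{\max}(M))}\det(\tau-M)\,\beta(\tau)\,d\tau .
\]
Write $G[v]=G(D^2v,\Lambda_-v)$ and $F[v]=F(D^2v,\Lambda_+v)$. Equation \eqref{eq:sketch} becomes
\begin{equation}\label{eq:GF}
G[W]=F[W]\quad\text{a.e.}
\end{equation}
Both $G$ and $F$ are locally Lipschitz. The first is nondecreasing in its arguments, and the second is nonincreasing.

Let $\ell_0<\ell_1<k_1<k_0$ be the values of $\tau$ at $t=t_0,b_*,a_*,s_0$. The support of $\gamma$ lies in $[\ell_0,\ell_1]$ and contains $\ell_0$. The support of $\beta$ lies in $[k_1,k_0]$ and contains $k_0$. Moreover,
\begin{equation}\label{eq:box}
\ell_0\le D^2W\le k_0,\qquad \ell_1|\xi|^2/2\le W\le k_1|\xi|^2/2 .
\end{equation}
Replacing $W$ by $c_1W+c_2|\xi|^2/2$ with $c_1>0$ amounts to an affine change of $\tau$. Replacing $W$ by $-W$ exchanges the roles of $G$ and $F$. We use both changes freely.

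\begin{lemma}\label{lem:contact}
Let $v(\xi,s)$ be continuous on $\R^n\times[0,s_1]$, with $v(\cdot,0)\le W$ and $v-W$ bounded above. For $s>0$, let $v$ be $C^1$ in $s$ and $C^2$ in $\xi$, with uniformly bounded Hessian. Suppose that for every $\theta>0$ there is $\iota>0$ such that $\partial_sv<\theta$ wherever $G[v]\le F[v]+\iota$. Then $v\le W$.
\end{lemma}

\begin{proof}
Otherwise there is $\theta>0$ such that, for all small $\iota>0$, the function $v-W-\theta s-\iota|\xi|^2$ attains a positive maximum. At the maximum, $s>0$ and $\partial_sv\ge\theta$. By Lemma~\ref{lem:bony}, \eqref{eq:GF} and monotonicity, $G\le F$ holds there for $v-\iota|\xi|^2$. So $G[v]\le F[v]+C\iota$ there, a contradiction.
\end{proof}

We shall apply this to the flows of the constant-coefficient operators
\begin{equation}\label{eq:gen}
\mathcal L=\tr(AD^2)+a\Delta_h,\qquad A>0,\quad a\ge0,\quad h\ne0 .
\end{equation}
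The operator $e^{s\mathcal L}$ averages translates of a function against a centred law with a smooth density. This is the law of a Gaussian vector of covariance $2sA$ plus $h$ times an independent centred Poisson variable of variance $2as/|h|^2$. If $v\in C^{1,1}$, then $|e^{s\mathcal L}v-v|\le Cs$.

For the next lemma, assume that for some $\eta\in(0,1)$
\begin{equation}\label{eq:margin}
|D^2W|\le1,\qquad|W|\le(1-\eta)|\xi|^2/2 .
\end{equation}
For small $\eps>0$ put $b=\frac\eps2(1-\frac\eta2)$, and define
\begin{gather*}
K_\eps(\xi,\zeta)=\frac{|\xi-\zeta|^2}{2\eps}+\frac b2(|\xi|^2+|\zeta|^2),\\
K^-v(\xi)=\sup_\zeta\big(v(\zeta)-K_\eps(\xi,\zeta)\big),\qquad K^+v(\zeta)=\inf_\xi\big(v(\xi)+K_\eps(\xi,\zeta)\big).
\end{gather*}
Note that $K^-v\le v'$ if and only if $v\le K^+v'$. The operator $K^-$ is monotone. It sends a paraboloid with Hessian $\lambda I$ to one with Hessian $\vartheta(\lambda)I$, where
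\[
\vartheta(\lambda)=\frac{\lambda-b}{1-\eps(\lambda-b)}-b=\lambda+\eps\Big(\lambda^2-1+\frac\eta2\Big)+O(\eps^2).
\]
For small $\eps$ we have $\vartheta'\ge1-C\eps$ on $[-2,2]$, and
\begin{equation}\label{eq:gain}
\vartheta(\lambda)\ge\lambda+\eps\eta/8\qquad\text{for }-1\le\lambda\le-1+\eta/8 .
\end{equation}
If $|D^2v|\le1$, the maximizer $\zeta$ is a bi-Lipschitz function of $\xi$. Differentiating, and comparing with supporting paraboloids, gives almost everywhere
\begin{equation}\label{eq:mob}
D^2K^-v(\xi)=\vartheta(D^2v(\zeta)),\qquad\Lambda_-K^-v(\xi)\ge\vartheta(\Lambda_-v(\zeta)).
\end{equation}

A \emph{lower class} is a set of functions $v$ of quadratic growth, with $v+|\xi|^2/2$ convex, that is stable under adding constants, averaging translates, and taking suprema of families lying below $W$. \emph{Upper classes} are defined symmetrically.

Given lower classes $\cC_\delta$ and upper classes $\cD_\delta$, let $W_\delta$ be the largest member of $\cC_\delta$ below $W$, and $W^\delta$ the smallest member of $\cD_\delta$ above $W$. These envelopes have Hessians bounded by $1$. Indeed, $\frac12(W_\delta(\cdot+h)+W_\delta(\cdot-h))-|h|^2/2$ belongs to $\cC_\delta$ and lies below $W$, so it lies below $W_\delta$.

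\begin{lemma}\label{lem:slide}
Assume \eqref{eq:margin}. Let $\cC_\delta$ and $\cD_\delta$, $0<\delta\le\delta_0$, be lower and upper classes that decrease as $\delta$ increases. Assume the following conditions and their symmetric counterparts.
\begin{enumerate}
\item[(i)] For each $\theta>0$, some $\cC_\delta$ contains all $v\in C^{1,1}$ with $D^2v\ge-1+\theta$. For $\theta=\eta$ one can take $\delta=\delta_0$.
\item[(ii)] $W_\delta\in\cD_\delta$ for all $\delta$.
\item[(iii)] For all small $\eps$ and all $\delta$, if $v\in\cC_\delta$ and $|D^2v|\le1$, then $K^-v\in\cC_{\delta'}$, where $\delta'=\min((1+\eps)\delta,\delta_0)$.
\end{enumerate}
Then $W\in\cC_{\delta_0}\cap\cD_{\delta_0}$.
\end{lemma}

\begin{proof}
By (i), the envelopes exist. Let $m=\nabla W(\xi)$. By \eqref{eq:margin}, for all $\zeta,\zeta'$,
\[
-\tfrac{1-\eta}2(|\zeta|^2+|\zeta'|^2)\le W(\zeta')-W(\zeta)\le m\cdot(\zeta'-\zeta)+\tfrac12|\zeta-\xi|^2+\tfrac12|\zeta'-\xi|^2 .
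\]
The choice $\zeta=(\xi+m)/(2-\eta)$, $\zeta'=(\xi-m)/(2-\eta)$ gives $|\nabla W(\xi)|^2\le(1-\eta)|\xi|^2$. Integrating along a segment and using Young's inequality, we get
\[
W(\zeta)-W(\xi)\le K_\eps(\xi,\zeta)-\tfrac{\eps\eta}8(|\xi|^2+|\zeta|^2).
\]
Take $\theta=\eps\eta/8$. The function $(1-\theta)W-\theta(1-\eta)|\xi|^2/2$ lies between $W-\theta|\xi|^2$ and $W$, and its Hessian is at least $-1+\theta\eta$. By (i), for some $\delta>0$ we have $W_\delta\ge W-\theta|\xi|^2$, and symmetrically $W^\delta\le W+\theta|\xi|^2$. For this $\delta$,
\begin{equation}\label{eq:rel}
K^-W^\delta\le W_\delta .
\end{equation}

We show that \eqref{eq:rel} passes from $\delta$ to $\delta'$. By (ii) and (iii), $K^-W^\delta\in\cC_{\delta'}$. It lies below $W$, so $K^-W^\delta\le W_{\delta'}$. Equivalently, $K^+W_{\delta'}\ge W^\delta\ge W$. By (ii) and (iii) again, $K^+W_{\delta'}\in\cD_{\delta'}$. Hence $K^+W_{\delta'}\ge W^{\delta'}$, which is \eqref{eq:rel} for $\delta'$.

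After finitely many steps we reach $\delta_0$. Then $W^{\delta_0}(\xi)-W_{\delta_0}(\xi)\le K_\eps(\xi,\xi)\le\eps|\xi|^2$. Let $\eps\to0$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:lc}}
Normalize so that $\ell_0=-1$ and $k_0=1$. By \eqref{eq:box}, condition \eqref{eq:margin} holds with one $\eta$ for all tangent functions at $z_*$.

\medskip\emph{Step 1: $1/G$ and $1/F$ are convex.} We use the Borell--Brascamp--Lieb inequality \cite{Bor,BL} in the following form. If $H(x,\tau)\ge0$ on $\R^N\times\R$ and $H^{-1/2}$ is convex, with the value $+\infty$ allowed, then $x\mapsto1/\int H(x,\tau)\,d\tau$ is convex.

The function $q_*^{-1/(n+2)}$ is convex. Before the affine normalization,
\[
\varrho(\tau):=\gamma(\tau)^{-1/(n+2)}=|\tau|\,q_*(1/|\tau|)^{-1/(n+2)}\qquad(\tau<0)
\]
is its perspective transform, so $\varrho$ is convex. The function $\mathsf d=\det(M-\tau)^{1/n}$ is concave in $(M,\tau)$ where $M>\tau$. The expression $\varrho^{1+n/2}\mathsf d^{-n/2}$ is convex in $(\varrho,\mathsf d)$, increasing in $\varrho$ and decreasing in $\mathsf d$. It equals $(\det(M-\tau)\gamma(\tau))^{-1/2}$, and the set $\{\tau<\ell,\ \tau<M\}$ is convex. Hence $1/G$ is convex in $(M,\ell)$.

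The function $1/G$ is finite on $\{M>-1,\ \ell>-1\}$ and tends to infinity at the boundary of this set. Its supporting affine functions have the form $c-\tr(AM)-a\ell$ with $A>0$ and $a\ge0$. The same holds symmetrically for $1/F$. So there are two families of pairs $(\cP,c)$ and $(\cN,c)$, with $\cP,\cN$ as in \eqref{eq:gen} and $c\in\R$, such that
\begin{equation}\label{eq:dual}
1/G[v]=\sup_{(\cP,c)}(c-\cP v),\qquad1/F[v]=\sup_{(\cN,c)}(c+\cN v).
\end{equation}
We may take the families to be countable.

\medskip\emph{Step 2: a lower bound on the mass.} Let $\cC_\delta$ consist of the functions $v$ of quadratic growth such that $v+|\xi|^2/2$ is convex and
\[
v\le e^{s\cP}v+s(1/\delta-c)\qquad\text{for all }s>0\text{ and all }(\cP,c).
\]
This is a lower class. By \eqref{eq:dual}, a $C^{1,1}$ function belongs to it exactly when $G[v]\ge\delta$ almost everywhere. Define $\cD_\delta$ symmetrically from $F$. We check the hypotheses of Lemma~\ref{lem:slide}.

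For (ii), let $v=e^{s\cN}W_\delta+s(c-1/\delta)$. Then $v(\cdot,s)\in\cC_\delta$, so $G[v]\ge\delta$. Also $\partial_sv\le1/F[v]-1/\delta$. Lemma~\ref{lem:contact} gives $v\le W$, and therefore $v\le W_\delta$. As this holds for all $s$ and all $(\cN,c)$, we have $W_\delta\in\cD_\delta$.

For (iii), let $\Gamma(\tau)=\int_{-\infty}^\tau\gamma$. Just to the right of $t_0$, the log-concave function $q_*$ is either nondecreasing or bounded between positive constants. So $\gamma/\Gamma\ge c/(1+\tau)$ just to the right of $-1$. Let $\theta_0\le\eta/8$ be small, and suppose $-1<\ell\le-1+\theta_0$ and $\ell\le M\le1$. The nonincreasing function $\det(M-\tau)\mathbf 1_{\tau<\ell}$ equals $\varpi((\tau,\infty))$ for a positive measure $\varpi$ on $(-\infty,\ell]$. Thus $G(M,\ell)=\int\Gamma\,d\varpi$. Since $\vartheta'\ge1-C\eps$, the bound \eqref{eq:gain} gives, for small $\eps$,
\[
G(\vartheta(M),\vartheta(\ell))\ge(1-C\eps)^n\int\Gamma\circ\vartheta\,d\varpi\ge(1-C\eps)^ne^{c\eps\eta/\theta_0}\,G(M,\ell).
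\]
Fix $\theta_0$ so small that the right side is at least $(1+\eps)G(M,\ell)$. If instead $\ell>-1+\theta_0$, then $\vartheta(\ell)\ge-1+\theta_0$, and
\[
G(\vartheta(M),\vartheta(\ell))\ge G\big((-1+\theta_0)I,-1+\theta_0\big)>0.
\]
Let $\delta_0$ be the smaller of this number and its counterpart for $F$. Then \eqref{eq:mob} gives (iii), and (i) follows from the monotonicity of $G$. We conclude that
\begin{equation}\label{eq:nondeg}
G[W]=F[W]\ge\delta_0\quad\text{a.e.}
\end{equation}
for every tangent function $W$ at $z_*$. In particular $|D^2W|\le1-c$, so Lemma~\ref{lem:crit}(b) applies to sequences of tangent functions.

\medskip\emph{Step 3: the reciprocal of the mass is a subsolution.} Put $U=1/G[W]$ and $U^*=\operatorname{ess\,sup}U\le1/\delta_0$. Choose $C_0$ such that the supporting affine functions of $1/G$ satisfy $C_0^{-1}\le A\le C_0$ and $a\le C_0$ wherever $|M|\le2$, $|\ell|\le2$ and $G\ge\delta_0/2$, and likewise for $1/F$. Let $\cM\phi$ be the infimum of $\mathcal L\phi$ over the operators \eqref{eq:gen} with these bounds. Suppose $|D^2v|\le1$, $G[v]\ge\delta_0$ and $F[v]\ge\delta_0$. If $\|D^2\phi\|_\infty$ is small, then \eqref{eq:dual} gives
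\begin{equation}\label{eq:pert}
1/G[v+\phi]\le1/G[v]-\cM\phi,\qquad1/F[v-\phi]\le1/F[v]-\cM\phi .
\end{equation}

From now on $t$ denotes an auxiliary time. A \emph{barrier} is a smooth function $\chi$ on $\R^n\times[0,2]$, bounded with all its derivatives, such that $\partial_t\chi\le\cM\chi$. A function $\Theta$ \emph{spreads} if, for every barrier, $\Theta\ge\chi(\cdot,0)$ a.e.\ implies $\Theta\ge\chi(\cdot,1)$ a.e. We claim that $U^*-U$ spreads.

A \emph{descending path} is a family $v(t)$, on an interval starting at $0$, of functions of quadratic growth with $v(t)+|\xi|^2/2$ convex, such that
\[
v(t+s)\le e^{s\cP}v(t)-sc\qquad\text{for all }(\cP,c).
\]
For families that are Lipschitz in $t$ and have bounded Hessians, this inequality is equivalent to $\partial_tv\le-1/G[v]$ almost everywhere. Let $V^-$ be the supremum of all descending paths with $v(0)\le W$. It is itself a descending path.

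Since $W-U^*t$ is descending, $V^-(0)=W$. Averaging translates as before gives $|D^2V^-|\le1$, and therefore $V^-(t+s)\le V^-(t)+Cs$. Following $W-U^*t$ up to time $s$ and then $V^-(t-s)-U^*s$ gives another descending path. So $V^-(t+s)\ge V^-(t)-U^*s$. Hence $-U^*\le\partial_tV^-\le-1/G[V^-]$ almost everywhere.

The last inequality also holds with $F$ in place of $G$. To see this, let $\widetilde V(t)$ be the average of $V^-$ over $[t,t+\iota]$. It is descending, it is $C^1$ in $t$, and $\widetilde V(0)\le W$. The function $v=e^{s\cN}\widetilde V(s)+sc$ satisfies
\[
G[v]\ge1/U^*,\qquad\partial_sv\le1/F[v]-1/G[v].
\]
Lemma~\ref{lem:contact} gives $v\le W$. Let $\iota\to0$. We find that the descending path $t\mapsto e^{s\cN}V^-(t+s)+sc$ starts below $W$, so it lies below $V^-$. Letting $s\to0$ gives $\partial_tV^-\le-1/F[V^-]$.

Define \emph{ascending paths} symmetrically, by $v(t+s)\ge e^{s\cN}v(t)+sc$. Let $V^+$ be the least one with $v(0)\ge W$. We have shown that $V^\pm(0)=W$ and
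\begin{equation}\label{eq:paths}
\max\big(1/G[V^\pm],1/F[V^\pm]\big)\le\pm\partial_tV^\pm\le U^*\quad\text{a.e.}
\end{equation}

Now let $\chi$ be a barrier with $U\le U^*-\chi(0)$. Take a small time step $\mathsf t$ and put $N=U^*+C\mathsf t$. By \eqref{eq:pert}, for a suitable $C$ the path $W+t(N-\chi(0))$ is ascending on $[0,\mathsf t]$. Hence
\begin{equation}\label{eq:up}
V^+(\mathsf t)-W\le\mathsf t\,(N-\chi(s))
\end{equation}
holds for $s=0$. Suppose that \eqref{eq:up} holds for some $s$, and consider
\[
v(t)=V^+(\mathsf t-t)-\mathsf t\,(N-\chi(s+t)),\qquad0\le t\le\mathsf t .
\]
Then $v(0)\le W$. By \eqref{eq:paths} and \eqref{eq:pert}, $\partial_tv\le-1/G[V^+]+\mathsf t\cM\chi\le-1/G[v]$. So $v$ is descending, and $v(\mathsf t)\le V^-(\mathsf t)$. This says that
\begin{equation}\label{eq:down}
W-V^-(\mathsf t)\le\mathsf t\,(N-\chi(s+\mathsf t)).
\end{equation}
Symmetrically, \eqref{eq:down} implies \eqref{eq:up} at $s+2\mathsf t$.

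Take $\mathsf t$ to be the reciprocal of a large odd integer and iterate. We get $W-V^-(\mathsf t)\le\mathsf t(N-\chi(1))$. Since $V^-(\mathsf t)\le e^{\mathsf t\cP}W-\mathsf tc$, letting $\mathsf t\to0$ gives $c-\cP W\le U^*-\chi(1)$ for every $(\cP,c)$. Thus $U\le U^*-\chi(1)$, as claimed.

\medskip\emph{Step 4: a blow-down has constant mass.} Take $R_j\to\infty$ such that $W_j=R_j^{-2}W(R_j\,\cdot)$ converges locally uniformly to some $\overline W$. The functions $\Theta_j=U^*-1/G[W_j]$ are nonnegative, they spread, and their essential infima over $B_1$ tend to zero.

By Lemma~\ref{lem:crit}(b), $W_j\to\overline W$ in $C^2$ near almost every point $\xi_0$. Near such a point, $\Delta_hW_j\to\Delta_h\overline W$ uniformly for bounded $h$. For large $h$, \eqref{eq:box} gives $\Delta_hW_j\ge\ell_1-C/|h|$, and likewise for $\overline W$. Since $G(M,\ell)$ depends on $\ell$ only through $\min(\ell,\ell_1)$, the functions $\Theta_j$ converge uniformly near $\xi_0$ to the continuous function $U^*-1/G[\overline W]$.

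Suppose this limit is positive at $\xi_0$. Then $\Theta_j\ge c$ on a fixed ball for large $j$. A multiple of the barrier in Lemma~\ref{lem:barrier} gives $\Theta_j\ge c'>0$ on $B_1$, a contradiction. Hence $G[\overline W]=F[\overline W]=1/U^*$ almost everywhere.

\medskip\emph{Step 5: a second blow-down is quadratic.} We may now assume that $F[W]$ is constant. Fix a unit vector $e$, let $h$ be a multiple of $e$, and put $Y=|h|^{-2}(W(\cdot+h)+W(\cdot-h)-2W)$. By \eqref{eq:dual},
\[
1/F[W]+\tfrac{|h|^2}2\cM Y\le1/F\big[W+\tfrac{|h|^2}2Y\big]\le1/F[W].
\]
The first inequality uses a supporting affine function at $(D^2W,\Lambda_+W)$. The second holds because the argument is an average of translates of $W$. So $\cM Y\le0$ almost everywhere.

It follows that $Y$ spreads. Otherwise there are a barrier $\chi$ and $\theta>0$ such that, for all small $\iota$, the function $\chi-Y-\theta t-\iota|\xi|^2$ has a positive maximum on $\R^n\times[0,1]$ at a time $t>0$. Lemma~\ref{lem:bony} would give $\theta\le\partial_t\chi\le\cM\chi\le C\iota$ there.

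The function $Y$ is an average of translates of $\partial_{ee}W$ by at most $|h|$, and constants may be added to barriers. Letting $h\to0$, we see that $\partial_{ee}W-\operatorname{ess\,inf}\partial_{ee}W$ spreads. The same holds for every dilation of $W$. The argument of Step 4 now shows that $\partial_{ee}$ of any blow-down of $W$ is constant, for every $e$. Such a blow-down is quadratic, and it is a dilation limit of the original tangent function.\qed

\subsection{Proof of Lemma~\ref{lem:2d}}
An entire solution in one variable becomes one in two variables when a dummy variable is added. So let $n=2$, and write $\lambda_1\le\lambda_2$ for the eigenvalues of a Hessian. For $\ell_0\le\ell\le k\le k_0$ put
\[
\mathbb F(\ell,k)=\int(\ell-\tau)_+(k-\tau)_+\gamma(\tau)\,d\tau-\int(\tau-\ell)_+(\tau-k)_+\beta(\tau)\,d\tau .
\]
This function is Lipschitz and nondecreasing. It is strictly increasing in $k$ if $\ell>\ell_0$, and strictly increasing in $\ell$ if $k<k_0$. Also
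\begin{equation}\label{eq:edge}
\mathbb F(\ell_0,k)<0\quad(k<k_0),\qquad\mathbb F(\ell,k_0)>0\quad(\ell>\ell_0).
\end{equation}
The monotonicity of $G$ and $F$ gives
\begin{equation}\label{eq:S}
\begin{aligned}
D^2v\ge\ell\text{ on }\R^n&\ \Longrightarrow\ G[v]-F[v]\ge\mathbb F(\ell,\lambda_2(D^2v)),\\
D^2v\le k\text{ on }\R^n&\ \Longrightarrow\ G[v]-F[v]\le\mathbb F(\lambda_1(D^2v),k).
\end{aligned}
\end{equation}

Let $\ell^*=\operatorname{ess\,inf}\lambda_1(D^2W)$ and $k^*=\operatorname{ess\,sup}\lambda_2(D^2W)$. By \eqref{eq:GF} and \eqref{eq:S}, $\mathbb F(\ell^*,k^*)=0$. If $\ell^*=k^*$, then $W$ is quadratic. Otherwise normalize so that $\ell^*=-1$ and $k^*=1$.

\medskip\emph{Step 1: \eqref{eq:margin} fails for every $\eta$.} Suppose that it holds, and let $0<\delta\le\delta_0:=\eta/8$. By strict monotonicity and \eqref{eq:edge}, $\mathbb F(-1,1-\delta)<0<\mathbb F(-1+\delta,1)$. So $\mathbb F$ has a zero $(\ell(\delta),k(\delta))$ with
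\[
k(\delta)-\ell(\delta)=2-\delta,\qquad-1<\ell(\delta)<-1+\delta.
\]
Two distinct zeros of this kind cannot be ordered coordinatewise. Hence $\ell(\delta)$ and $-k(\delta)$ are nondecreasing and $1$-Lipschitz.

Let $\cC_\delta$ and $\cD_\delta$ consist of the functions $v$ of quadratic growth for which $v-\ell(\delta)|\xi|^2/2$ and $k(\delta)|\xi|^2/2-v$, respectively, are convex. Condition (i) of Lemma~\ref{lem:slide} is clear, and (iii) follows from \eqref{eq:gain} and \eqref{eq:mob}.

For (ii), take $A>0$ with $\tr A=1$, and let $v=e^{s\tr(AD^2)}W_\delta-sk(\delta)$. Then $D^2v\ge\ell(\delta)$. Wherever $G[v]\le F[v]+\iota$, \eqref{eq:S} and strict monotonicity give $\lambda_2(D^2v)\le k(\delta)+o(1)$ as $\iota\to0$. So $\partial_sv\le o(1)$ there. By Lemma~\ref{lem:contact}, $v\le W$, and hence $v\le W_\delta$. Thus $\tr(AD^2W_\delta)\le k(\delta)$ for all such $A$, which is (ii).

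Lemma~\ref{lem:slide} now gives $D^2W\ge\ell(\delta_0)>-1$. This contradicts $\ell^*=-1$.

\medskip\emph{Step 2: rigidity.} By Step 1 and symmetry, we may assume that $2W(\xi_j)/|\xi_j|^2\to-1$ for some $\xi_j\ne0$. Then \eqref{eq:box} gives $\ell_0<\ell_1\le-1$, and \eqref{eq:edge} gives $k_0>1$.

Put $\delta_1=1+\lambda_1(D^2W)$ and $\delta_2=1-\lambda_2(D^2W)$. Since $\Lambda_-W\ge-1$, almost everywhere
\[
0=G[W]-F[W]\ge\mathbb F(-1,1-\delta_2)+\delta_1\int(-1-\tau)_+\gamma(\tau)\,d\tau\ge c\delta_1-C\delta_2 .
\]
In the same way $\delta_2\le C\delta_1$.

After a rotation and along a subsequence, $\xi_j/|\xi_j|\to e_1$ and $|\xi_j|^{-2}W(|\xi_j|\,\cdot)\to\overline W$. Let $P(\xi)=((\xi\cdot e_2)^2-(\xi\cdot e_1)^2)/2$ and $N=D^2(W-P)$. If $\phi$ is the angle between $e_1$ and the first eigenvector of $D^2W$, then
\[
N_{11}=\delta_1+(\lambda_2-\lambda_1)\sin^2\phi,\qquad-N_{22}=\delta_2+(\lambda_2-\lambda_1)\sin^2\phi .
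\]
Hence $0\le cN_{11}\le-N_{22}\le CN_{11}$. These linear inequalities pass to $\overline N=D^2(\overline W-P)$, and they imply $|\overline N|^2\le-C\det\overline N$. So the Lipschitz map $(\partial_1(\overline W-P),-\partial_2(\overline W-P))$ is quasiregular.

The nonnegative convex function $\overline W+|\xi|^2/2$ vanishes at $0$ and at $e_1$. So it vanishes, with its gradient, on $[0,e_1]$, and the quasiregular map vanishes on this segment. A nonconstant quasiregular map of the plane has discrete fibres, by the Sto\"{\i}low factorization \cite[Chapter~5]{AIM}. Therefore $\overline W=P$.\qed

\section{Auxiliary Results}\label{sec:aux}

\begin{lemma}\label{lem:lines}
Let $z_*$ be active. For affine maps $l,l':[-L,L]\to\R^d$ close to $X(z_*,\cdot)$,
\[
\|p\circ l-p\circ l'\|_{L^1}+\|q\circ l-q\circ l'\|_{L^1}\le C\|l-l'\|_\infty^\alpha .
\]
\end{lemma}

\begin{proof}
First let $p$ be log-concave. Choose $t_1$ and $\rho>0$ such that $p\ge c$ on the ball of radius $2\rho$ about $X(z_*,t_1)$. Write $\|l-l'\|_\infty=\theta\rho$. Then $l'((1-\theta)t+\theta t_1)=(1-\theta)l(t)+\theta x$ for some $x$ in this ball. So
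\[
p\big(l'((1-\theta)t+\theta t_1)\big)\ge p(l(t))^{1-\theta}c^\theta\ge(1-C\theta)\,p(l(t)).
\]
The function $p\circ l'$ is bounded and unimodal, so the left side is within $C\theta$ of $p\circ l'$ in $L^1$. Hence $\int(p\circ l-p\circ l')_+\le C\theta$, and we may exchange $l$ and $l'$. Under (B), apply this to the indicator of the convex set and multiply by the H\"older factor. The same proof works for $q$.
\end{proof}

The next lemma is a form of Bony's maximum principle \cite{Bon}.

\begin{lemma}\label{lem:bony}
Let $v\in C^{1,1}(\R^n)$ and $\phi\in C^2\cap C^{1,1}(\R^n)$. Suppose that $v-\phi$ has a global minimum at $\xi_0$. Outside any given null set there are points $\xi_j\to\xi_0$ such that
\[
D^2v(\xi_j)\ge D^2\phi(\xi_0)-o(1),\qquad\Delta_hv(\xi_j)\ge\Delta_h\phi(\xi_0)-o(1)\quad\text{uniformly in }h.
\]
\end{lemma}

\begin{proof}
For $|m|\le\theta^2$, the function $v-\phi+\theta|\xi-\xi_0|^2-m\cdot\xi$ attains its global minimum within distance $\theta$ of $\xi_0$. The vector $m$ is a Lipschitz function of the minimizer, so the minimizers form a set of positive measure. At almost all of them, $D^2v\ge D^2\phi-2\theta$ and $\Delta_hv\ge\Delta_h\phi-2\theta$ for all $h$. It remains to note that the functions $\Delta_h\phi$ are equicontinuous at $\xi_0$. For small $h$ this follows from $\phi\in C^2$, and for the other $h$ from $|\nabla\Delta_h\phi|\le C/|h|$.
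\end{proof}

\begin{lemma}\label{lem:barrier}
For every ball $B_\rho(\xi_0)$ there is a barrier $\chi$ with $\chi(\cdot,0)\le\mathbf 1_{B_\rho(\xi_0)}$ and $\inf_{B_1}\chi(\cdot,1)>0$.
\end{lemma}

\begin{proof}
Let $H(\xi,t)=t^{-N}\exp(-C_0|\xi-\xi_0|^2/t)$ with $N=2(n+1)C_0^2$. The inequality $e^x\ge1+x$ gives $\Delta_hH\ge-2C_0H/t$. Therefore
\[
\cM H\ge\Big(\frac{4C_0|\xi-\xi_0|^2}{t^2}-\frac Nt\Big)H\ge\partial_tH .
\]
Take $\chi(\xi,t)=s^NH(\xi,t+s)-e^{-C_0\rho^2/s}$ with $s>0$ small.
\end{proof}

\begin{example}\label{ex:cont}
We construct positive continuous densities on two disjoint balls in $\R^3$ for which none of $\sigma$, $T$ and $x\mapsto\pi^0_x$ has a continuous version in $\T$.

Let $\X$ and $\Y$ be the unit balls centred at $(0,0,-2)$ and $(0,0,2)$. Let $\chi\in C_c^\infty(B_{1/4})$ equal $1$ near $0\in\R^2$. For small $\delta>0$ put
\[
w(z)=\delta\chi(z)\,z_1z_2\sin\log\log(1/|z|),\qquad k(z)=\delta^2\sin^2\log\log(1/|z|).
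\]
Then $w$ is smooth away from $0$, and $|D^2w|\le C\delta$. Define $e$, $X$ and $Q_z$ from $w$ as before. As $z\to0$,
\[
Q_z(t)=1-k(z)t^2+o(1).
\]
For small $\delta$, the map $X$ gives bi-Lipschitz coordinates on the slab $\{|x_3|\le3\}$. The function $u(X(z,t))=w(z)+t$ has gradient $e(z)$ there, so it is $1$-Lipschitz.

Let $p$ be uniform on $\X$. On the chord of $\Y$ with label $z$, let $q$ be the constant that makes $\int(q_z-p_z)Q_z=0$. For $|z|\ge1/4$ the chords are vertical, and this constant equals the value of $p$. It tends to the same value as $z\to0$, because $1-kt^2$ is even. So $q$ is positive and continuous on $\Y$. Mass is balanced on almost every line, and so $u$ is a Kantorovich potential. The open segment from $(0,0,-3)$ to $(0,0,3)$ lies in $\T$.

Away from the vertical axis, all three objects are continuous near this segment. As $z\to0$, however, $k(z)$ oscillates between $0$ and $\delta^2$.
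\begin{itemize}
\item By \eqref{eq:sigma}, $\sigma(z,0)=|\X|^{-1}(2-\frac{26}3k(z))+o(1)$, which has no limit.
\item The monotone map between the weights $1-ks^2$ on $[-3,-1]$ and $1-kt^2$ on $[1,3]$ sends $-2$ to $2$ if $k=0$, and to a smaller number if $k>0$.
\item Since $n=2$, \eqref{eq:schr} shows that $e^{-\mathfrak g_z}$ is affine. So each limit of $\pi^0_{X(z,s)}$ as $z\to0$ has density proportional to $(t-s)(1-kt^2)/(t-\bar s)$ on $[1,3]$, for some $\bar s\in[-3,-1]$. Comparing degrees shows that the limits with $k=0$ and $k=\delta^2$ differ.
\end{itemize}
\end{example}

\end{document}
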